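\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\ball}{\mathit{Ball}}
\newcommand{\tO}{\tilde O}

\title{Decremental Single-Source Shortest Paths on Undirected Graphs in Polylogarithmic Amortized Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of maintaining $(1+\epsilon)$-approximate distances from a source in an undirected graph with $n$ nodes, $m$ edges, and integer weights between $1$ and $W$, while edges are deleted and weights are increased. Henzinger, Krinninger, and Nanongkai~[JACM 2018] solved it in $m^{1+o(1)}\log W$ expected total time against an oblivious adversary. Their result has since been derandomized and extended to directed graphs, but the smallest known overhead over linear time has remained $2^{\tO(\sqrt{\log n})}$.

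We make the overhead polylogarithmic. Our total update time is $O(m\epsilon^{-3}\log W\polylog n)$ and our query time is constant. One version of the algorithm is always correct and meets this bound in expectation against an oblivious adversary. A second version is correct and meets the bound with high probability against an \emph{adaptive} adversary. We also obtain a decremental all-pairs distance oracle whose stretch, query time, and amortized update time are all polylogarithmic.

The algorithm uses no hop set. It performs local gradient steps on a concave function of the distance labels, in directions supplied by neighborhood covers. The quality of the covers affects the number of steps but not the accuracy of the labels. This lets us build the covers scale by scale with no accumulation of error or running time.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

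An instance of the \emph{decremental single-source shortest paths (SSSP)} problem consists of an undirected graph $G$, whose edge weights are integers between $1$ and $W$, and a source $s$. The following operations arrive online.
\begin{itemize}[itemsep=0pt]
\item \textsc{Delete}$(e)$ removes the edge $e$.
\item \textsc{Increase}$(e,w)$ raises the weight of $e$ to $w$.
\item \textsc{Distance}$(v)$ asks for a number $\delta(s,v)$ between $\dist_G(s,v)$ and $(1+\epsilon)\dist_G(s,v)$.
\end{itemize}
The first two are called \emph{updates}. We want constant query time and a small \emph{total update time}, measured in the number $n$ of nodes and the initial number $m$ of edges. The notation $\tO$ suppresses factors polylogarithmic in $n$. As usual, we leave out the constant time needed to read each update; this matters only for very long sequences of tiny weight increases.

\paragraph{Related Work}
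Even and Shiloach~\cite{ES81} maintain exact distances in unweighted graphs in total time $O(mn)$. This is essentially optimal under the online matrix-vector conjecture~\cite{HKNS15}. For constant $\epsilon$, Bernstein and Roditty~\cite{BR11} obtained $n^{2+o(1)}$ in unweighted graphs. Our starting point is the theorem of Henzinger, Krinninger, and Nanongkai~\cite{HKN18}, who gave a Las Vegas algorithm with expected total update time
\[
m^{1+O(\log^{5/4}((\log n)/\epsilon)/\log^{1/4}n)}\log W
\]
against an oblivious adversary. Work of Chechik~\cite{Che18} and of \L\k{a}cki and Nazari~\cite{LN22} lowered this to $m\,2^{\tO(\sqrt{\log n})}$ for constant $\epsilon$ and polynomial weights. To our knowledge this is the best previous bound for sparse graphs. Polylogarithmic overhead was known for very dense graphs, through the $\tO(n^2\log W)$-time algorithms of~\cite{BC16,Ber17}.

Other work has removed assumptions at the price of a larger subpolynomial factor. Bernstein, Probst Gutenberg, and Saranurak~\cite{BPS21} achieved time $m^{1+o(1)}$ deterministically. Recently Cui, Li, Miao, and Wang~\cite{CLMW26}, building on the interior point method of van den Brand et al.~\cite{BCK24}, achieved time $m^{1+o(1)}\epsilon^{-1}\log W$ deterministically even in directed graphs. Their overhead is polynomial in the quality $2^{O(\log^{5/6}m\log\log m)}$ of a dynamic cut data structure.

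The algorithms of~\cite{HKN18,LN22} rest on hop sets. As discussed in~\cite{LN22}, the lower bounds of Abboud, Bodwin, and Pettie~\cite{ABP18} are an obstacle to reaching overhead $\poly(\log n,1/\epsilon)$ in this way.

\paragraph{Our Results}
We solve decremental $(1+\epsilon)$-approximate SSSP with constant query time and total update time
\[
\tO(m\epsilon^{-3}\log W).
\]
Theorem~\ref{thm:main} gives this bound in two forms. The first is in the model of~\cite{HKN18}: the answers are always correct, and the time bound holds in expectation against an oblivious adversary. Its proof uses no outside tool beyond Dijkstra's algorithm and search trees. The second holds with high probability against an adaptive adversary, even one that sees the whole state of the algorithm. For $1/\epsilon=\polylog n$ and polynomial weights, both are optimal up to polylogarithmic factors at every density.

The second form uses randomness only in the cut player of a static cut-matching game. A known deterministic cut player therefore gives a deterministic algorithm with overhead $2^{O(\log^{2/3}n(\log\log n)^{1/3})}$. We do not obtain polylogarithmic overhead deterministically. Like the main theorem of~\cite{HKN18} and the decremental result of~\cite{CLMW26}, our theorem concerns distance estimates and does not report paths.

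For polynomial weights, our construction also gives a decremental algorithm for all-pairs shortest paths (APSP) with total update time $\tO(m)$ and query time $O(\log^2n)$. Its stretch is $O(\log^2n)$ against an oblivious adversary and $\polylog n$ against an adaptive one (Theorem~\ref{thm:apsp}). Guarantees of this type were known for edge insertions~\cite{FNP23}.

\paragraph{Outline}
Section~\ref{sec:prelim} defines covers and lists the results we cite. Section~\ref{sec:overview} explains the ideas and their origins. Section~\ref{sec:sssp} shows that covers of small radius suffice for maintaining accurate distances up to a larger depth. Section~\ref{sec:cores} uses the same covers to maintain a \emph{core}, which serves as the center of a cluster. Section~\ref{sec:covers} combines the two to maintain a cover of the next radius. Section~\ref{sec:together} derives the theorems.

\section{Preliminaries}\label{sec:prelim}

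We write $w(e)$ for the current weight of an edge and $G|U$ for the subgraph induced by $U$. For a set $K$ of nodes, $\dist_G(K,v)$ is the distance from $v$ to the nearest node of $K$; it is $\infty$ if $K=\emptyset$. An \emph{oblivious} adversary chooses all updates beforehand. An \emph{adaptive} adversary may inspect the state of the algorithm before each update. ``With high probability'' means with probability at least $1-n^{-c}$ for any desired constant $c$. We assume that no node is initially isolated, that $W\ge2$, and that a weight fits in a machine word. For one union bound we also assume $\log W\le n^{O(1)}$.

A graph is \emph{standard} if its maximum degree is at most $3$ and its weights are positive integers bounded by $n^{O(1)}$. In Sections~\ref{sec:sssp}--\ref{sec:covers}, $G=(V,E)$ is a standard graph with $n\ge2$ nodes, and all numerical parameters, including $1/\epsilon$, are at most $n^{O(1)}$.

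\paragraph{Covers}
Let $\omega=\lceil\log_2(3n)\rceil$, let $\Delta$ be a positive integer, and let $\beta\ge1$. A \emph{$(\Delta,\beta)$-cover} of $G$ is a family of node sets, called \emph{clusters}. Each cluster $C$ comes with a function $g_C\colon V\to\{0,\dots,\Delta\}$ that is positive exactly on $C$. We require the following.
\begin{enumerate}[label=\textbf{C\arabic*},itemsep=0pt]
\item\label{C1} $|g_C(u)-g_C(v)|\le w(u,v)$ for every cluster $C$ and edge $(u,v)$.
\item\label{C2} For every node $v$ there is a cluster $C$ with $g_C(v)=\Delta$.
\item\label{C3} Any two nodes of a cluster are at distance at most $\beta\Delta$ in $G$.
\item\label{C4} Every node lies in at most $\omega$ clusters.
\end{enumerate}
A node $v$ \emph{moves} when one of its values $g_C(v)$ changes or a new cluster containing it is created. A cover is \emph{maintained} if \ref{C1}--\ref{C4} are restored after each update, all moves are reported, and
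\begin{enumerate}[label=\textbf{C\arabic*},start=5]
\item\label{C5} every node moves $O(\log^2n)$ times in total.
\end{enumerate}
A cover with $\Delta=2^j$ has \emph{level} $j$. At level $0$ we always use the singleton clusters, which never change. An algorithm that uses maintained covers processes each update after those covers have processed it.

\begin{observation}\label{obs:padding}
If $\dist_G(u,v)<\Delta$, then some cluster contains both $u$ and $v$.
\end{observation}
\begin{proof}
Choose $C$ with $g_C(u)=\Delta$. Then $g_C(v)>0$ by \ref{C1}.
\end{proof}

\paragraph{Flows and Expanders}
The remaining tools are needed only against adaptive adversaries. Consider an undirected multigraph with $m'$ edges and polynomially bounded positive integer lengths $\ell_e$. Orient its edges arbitrarily. A \emph{flow} is a real vector $f$ on the edges. Its \emph{demand} at a node is its net inflow there, and $\cost(f)=\sum_e\ell_e|f_e|$. The first lemma is the primal-dual form of approximate transshipment.

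\begin{lemma}[\cite{RGH22}]\label{lem:transshipment}
Given a node vector $r$ that sums to zero on each component, one can deterministically compute in time $\tO(m')$ a flow $f$ with demand $r$ and a node vector $z$ such that $\cost(f)\le2\,r\cdot z$ and $|z(u)-z(v)|\le\ell_e$ for every edge $e=(u,v)$.
\end{lemma}

\begin{lemma}[\cite{KP15,ST83}]\label{lem:rounding}
Given a flow $f$ with integral demand, one can deterministically compute in time $\tO(m')$ an integral acyclic flow $\hat f$ with the same demand and $|\hat f_e|\le\lceil|f_e|\rceil$ for every edge $e$.
\end{lemma}

The \emph{cut-matching game} is played on a set $X$ of even size at most $n$. In each round the cut player splits $X$ into two halves, and the opponent answers with a perfect matching between them. A cut player has \emph{overhead} $\Gamma$ if it stops within $\Gamma$ rounds, runs in time $O(\Gamma|X|)$, and ensures that at least $|S|/\Gamma$ of the matching edges leave every set $S$ with $|S|\le|X|/2$.

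\begin{lemma}[\cite{KRV09,CGL20}]\label{lem:game}
There is a randomized cut player that, against every opponent, has overhead $\polylog n$ with high probability. There is a deterministic cut player with overhead $2^{O(\log^{2/3}n(\log\log n)^{1/3})}$.
\end{lemma}

For the first statement, repeat the game of~\cite{KRV09} $O(\log n)$ times, so that the failure probability is small in $n$ even if $X$ is small. The player of~\cite{CGL20} with parameter $r$ uses $O(\log n)$ rounds and time $|X|^{1+O(1/r)}(\log n)^{O(r^2)}$, and it ensures expansion $(\log n)^{-O(r)}$. Its last round asks to match a set of at most $|X|/2$ nodes into its complement, and any bisection with that set on one side serves this purpose. Taking $r=\Theta((\log n/\log\log n)^{1/3})$ gives the second statement.

The \emph{volume} of a node set is the sum of its degrees. A graph has \emph{conductance} at least $\alpha$ if the number of edges in every cut is at least $\alpha$ times the smaller of the volumes of its two sides. The next lemma is expander pruning, combined with the usual diameter bound for expanders.

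\begin{lemma}[\cite{SW19}]\label{lem:pruning}
Suppose a multigraph with $m'$ edges and conductance at least $\alpha$ undergoes at most $\alpha m'/10$ edge deletions. A deterministic algorithm with total time $\tO(m'/\alpha)$ maintains a growing set of \emph{pruned} nodes with the following properties. After $i$ deletions this set has volume at most $8i/\alpha$, and the other nodes induce a graph of diameter $O(\log(2m')/\alpha)$.
\end{lemma}

\section{Technical Overview}\label{sec:overview}

\paragraph{General Idea}
Like~\cite{HKN18}, we alternate between two tasks over increasing distance scales. Clusters help to maintain distances, and distances help to maintain larger clusters. The difficulty with such a scheme is that losses multiply. If each round loses a factor $\log n$ in quality, one can afford only a few rounds, and each of them must bridge a large range of distances. Balancing the two costs gives an overhead of $2^{\tO(\sqrt{\log n})}$.

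We arrange that the quality $\beta$ of the existing covers enters only the \emph{running time} of the next round. The quality of the new cover and its number of moves do not depend on $\beta$. Thus the same $\beta$ works at all $O(\log n)$ levels, and the running times of the levels add. Rozho\v{n} et al.~\cite{RGH22} used a cycle of reductions with this property for static parallel shortest paths. Our task is to make such a cycle work under deletions.

\paragraph{Local Gradient Steps}
We maintain labels $\phi(v)$ and try to maximize $\sum_v\phi(v)$ minus a steep penalty for edges on which $\phi$ changes by more than the weight. This follows the gradient methods for transshipment~\cite{She17,BFKL21,Li20,ASZ20}. Updates only reduce the penalty, so the objective never decreases; this advantage of the dual problem was used in~\cite{BCK24}. The idea that near-stationarity of a single potential can certify all distances at once appears in~\cite{CLMW26}, with logarithmic barriers and minimum-ratio cuts.

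Our directions of ascent are products of partitions of unity, similar to those in the oblivious routing of~\cite{RGH22}. We cut the clusters along level sets of $\phi$ and confine every step to one resulting cell. A step is taken only if the gradient is large compared with the size of the cell and the flow through it. The gain then pays for relabeling the whole cell. When no step is available, we test the gradient against the exponential of the error and conclude that \emph{every} label is accurate.

\paragraph{Covers and Cores}
Each cluster monitors the distances from its core. When a node gets too far away, we split off a ball around it, as in Chuzhoy's decremental covers~\cite{Chu21}. A product of weights keeps the overlap logarithmic at every node. If the ball contains most of the cluster, we choose a new core instead.

Against an oblivious adversary, one random node is a good core, as in~\cite{CZ20}. Against an adaptive adversary we embed an expander and use congestion balancing, following the robust cores of~\cite{BPS20,BPS21}. The new point is that the diameter of the core must not depend on $\beta$. We embed the expander along paths that are short in $G$ itself, and keep using a path after some of its edges are deleted. While only about a $1/\beta$ fraction of its length has been disturbed, the lower covers certify that all its gaps can be bridged cheaply.

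\section{From Covers to Approximate SSSP}\label{sec:sssp}

We will run the SSSP algorithm inside clusters, so we formulate it for a subset $U$ of the nodes. Its lower bound refers to distances in $G$, and its upper bound refers to distances in $G|U$. For $U=V$ these agree.

\begin{proposition}\label{prop:sssp}
Let $U\subseteq V$ be fixed, let $K\subseteq U$ be a set that only loses nodes, let $D\ge1$ be an integer, and let $0<\epsilon\le1$. Assume that a $(2^j,\beta)$-cover of $G$ is maintained for every $j\ge1$ with $2^j\le\epsilon D/\beta$. Then a deterministic algorithm \textsc{Labels}, which may be started at any time, explicitly maintains values $\delta(v)$ for $v\in U$ such that:
\begin{enumerate}[label=\textbf{A\arabic*},itemsep=0pt]
\item\label{A1} $\delta(v)\ge\min(D,\dist_G(K,v))$.
\item\label{A2} $\delta(v)\le\min(D,\dist_{G|U}(K,v))+\epsilon D$.
\item\label{A3} The total time is $\tO(|U|\beta^2/\epsilon^3)$, plus $\tO(1)$ for each update to $G|U$.
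\end{enumerate}
\end{proposition}

\subsection{Algorithm Description}

\paragraph{Parameters}
Set $\theta=\epsilon/7$. Let $q$ be the smallest positive even integer with $(1+\theta)^{q-1}\ge10qDn$. Then $q=O(\log n/\epsilon)$ and $(1-\theta)^{q-1}\le1/10$. Set
\[
F=10qDn,\qquad \mu=\frac{\ln(24nF)}{\theta D}.
\]
Let $k\ge0$ be the largest integer with $\mu(\beta+4)2^k\le1/2$, or $k=0$ if there is none, and put $\Delta=2^k$. If $k\ge1$, then $\Delta\le\epsilon D/\beta$. So in all cases the covers of levels $0,\dots,k$ are available and $\Delta\le D$. By the maximality of $k$, we have $D/\Delta=\tO(\beta/\epsilon)$. Finally set
\[
L=96\omega(k+1),\qquad \gamma=\frac{\Delta}{320\,\omega D},
\]
and let $\eta$ be the largest power of two that is at most $\gamma/(60qL^2)$.

\paragraph{The Potential}
We work in an auxiliary multigraph on $U$ and one more node $o$. Its \emph{inner} edges are the edges of $G|U$ of weight at most $D$, with length $\ell_e=w(e)$. Every $v\in U$ has an edge of length $\Delta+D$ to $o$. Every $v\in K$ has a second edge to $o$, of length $\Delta$. Thus each node of $U$ has at most $5$ edges, all lengths lie in $[1,2D]$, and edges only get longer or disappear.

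We maintain labels $\phi\colon U\to\mathbb R$, initially zero. Every function on $U$ is extended by the value $0$ at $o$. The \emph{slope} of an edge $e=(u,v)$ is $\sigma_e=|\phi(u)-\phi(v)|/\ell_e$. Define
\[
\Phi(\phi)=\sum_{v\in U}\phi(v)-\frac1q\sum_e\ell_e\sigma_e^q .
\]
Since $q$ is even, $\Phi$ is a polynomial in the labels. Put $f_e=\sigma_e^{q-1}$, and write every edge as $e=(u,v)$ with $\phi(u)\le\phi(v)$. The gradient $r=\nabla\Phi(\phi)$ then satisfies
\begin{equation}\label{eq:gradient}
r\cdot z=\sum_{v\in U}z(v)+\sum_{e=(u,v)}f_e\,(z(u)-z(v))\qquad\text{for all }z\colon U\to\mathbb R.
\end{equation}
The \emph{load} of $v\in U$ is $M(v)=D+\sum_{e\ni v}\ell_ef_e$. For $Q\subseteq U$ let $M(Q)=\sum_{v\in Q}M(v)$.

\paragraph{Cells and Bumps}
A \emph{cell} of level $j\le k$ is a pair $S=(C,t)$, where $C$ is a cluster of level $j$ and $t$ is an integer. For $v\in U$ let
\[
g_S(v)=\min\Bigl(g_C(v),\ \max\bigl(0,\ 2^{j+1}-\bigl|\lfloor\phi(v)\rfloor-t2^j\bigr|\bigr)\Bigr).
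\]
We also write $S$ for the set of nodes of $U$ on which $g_S$ is positive, and we ignore empty cells. Every node $v\in U$ lies in at most $4\omega$ cells of level $j$, and the maximum of $g_S(v)$ over these cells is $2^j$. Order the cells of each level lexicographically, using fixed identifiers for the clusters, and define
\[
p_S(v)=2^{-j}\Bigl(\max_{S'\le S}g_{S'}(v)-\max_{S'<S}g_{S'}(v)\Bigr).
\]
Here $S'$ ranges over cells of level $j$, and an empty maximum is $0$. The function $p_S$ is nonnegative and vanishes outside $S$. The functions $p_S$ of one level sum to $1$ at every node of $U$. For convenience we add a level $k+1$ with a single cell $\top$ and $p_\top=1$.

Cells of level $k$ are called \emph{top cells}. The \emph{bumps} of a top cell $Q$ are the functions
\[
b_{Q,S,S'}=2^j\,p_Q\,p_S\,p_{S'},
\]
where $0\le j\le k$, the cell $S$ has level $j$, and the cell $S'$ has level $j+1$. The \emph{imbalance} of $Q$ is $I(Q)=\sum_b|r\cdot b|$, where $b$ ranges over the bumps of $Q$.

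\paragraph{The Algorithm}
At the start, and after each change to $G$ or $K$, we do the following. While there is a top cell $Q$ with $I(Q)>\gamma M(Q)$, perform the \emph{step}
\[
\phi\gets\phi+\eta\sum_{b\text{ bump of }Q}\operatorname{sign}(r\cdot b)\,b .
\]
The right-hand side is evaluated with the old labels. Afterwards the cells and bumps are those of the new labels. When the loop ends, the estimate of $v$ is $\delta(v)=\phi(v)-\Delta+5\theta D$.

\subsection{Running Time Analysis}

Initially $\Phi=0$. Removing or lengthening an edge cannot decrease $\Phi$, because the penalty of $e=(u,v)$ is $|\phi(u)-\phi(v)|^q/(q\ell_e^{q-1})$. Changes to the covers do not affect $\Phi$. We will show that a step taken when $\Phi\ge0$ increases $\Phi$. By induction, $\Phi\ge0$ then holds at all times.

\begin{lemma}\label{lem:slopes}
If $\Phi(\phi)\ge0$, then $f_e\le F$ and $\sigma_e\le1+\theta$ for every edge $e$, and $\Phi(\phi)\le3D|U|$.
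\end{lemma}
\begin{proof}
Let $\sigma$ be the largest slope. The edges to $o$ show that $|\phi(v)|\le2D\sigma$ for all $v$. Since $\Phi\ge0$ and all lengths are at least $1$, we get $\sigma^q/q\le2Dn\sigma$. Hence $\sigma^{q-1}\le F\le(1+\theta)^{q-1}$. In particular, every label is at most $2D(1+\theta)\le3D$.
\end{proof}

\begin{lemma}\label{lem:smooth}
Suppose $\Phi(\phi)\ge0$. Let $\xi$ be a linear combination of the bumps of a top cell $Q$ with coefficients in $[-1,1]$. Then $\xi$ vanishes outside $Q$, we have $|\xi(v)|\le2\Delta$ for all $v$, and $|\xi(u)-\xi(v)|\le L\ell_e$ for every edge $e=(u,v)$.
\end{lemma}
\begin{proof}
The bumps of $Q$ are nonnegative and sum to $\sum_{j\le k}2^jp_Q\le2\Delta p_Q$. This proves the first two claims. It also proves the third for edges at $o$, which have length at least $\Delta$.

Let $e=(u,v)$ be an inner edge. By Lemma~\ref{lem:slopes}, the labels of $u$ and $v$ differ by at most the integer $2\ell_e$, and hence so do their floors. Together with \ref{C1}, this shows that each $g_S$ changes by at most $2\ell_e$ along $e$. The same holds for any maximum of such functions. At most $8\omega$ cells of level $j$ contain $u$ or $v$, so
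\[
\sum_{S\text{ of level }j}|p_S(u)-p_S(v)|\le32\omega\ell_e/2^j.
\]
Now change the three factors of a bump one at a time, and use that the functions of each level sum to $1$. For each $j$ this gives
\[
\sum_{S,S'}|b_{Q,S,S'}(u)-b_{Q,S,S'}(v)|\le2^j\cdot32\omega\ell_e\bigl(2^{-k}+2^{-j}+2^{-j-1}\bigr)\le96\omega\ell_e ,
\]
where $S$ has level $j$ and $S'$ has level $j+1$. Summing over $j$ completes the proof.
\end{proof}

The next lemma and Lemma~\ref{lem:upper} each leave a factor $2$ of slack for rounding errors.

\begin{lemma}\label{lem:progress}
In the situation of Lemma~\ref{lem:smooth}, if $r\cdot\xi\ge\gamma M(Q)/2$, then
\[
\Phi(\phi+\eta\xi)\ge\Phi(\phi)+\eta\gamma D|Q|/4 .
\]
\end{lemma}
\begin{proof}
On the segment from $\phi$ to $\phi+\eta\xi$, only edges incident to $Q$ change their slope, and they change it by at most $\eta L\le1/q$. Moreover,
\[
(\sigma_e+1/q)^{q-2}\le(1+1/q)^q\max(1,\sigma_e)^{q-2}\le3(1+f_e).
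\]
So for $0\le t\le\eta$ the second derivative of $t\mapsto\Phi(\phi+t\xi)$ has absolute value at most
\[
3qL^2\sum_{v\in Q}\sum_{e\ni v}\ell_e(1+f_e)\le30qL^2M(Q).
\]
By Taylor's theorem, the gain is at least $\eta\gamma M(Q)/2-15\eta^2qL^2M(Q)\ge\eta\gamma M(Q)/4$. Finally, $M(Q)\ge D|Q|$.
\end{proof}

\begin{lemma}[Running Time (Property~\ref{A3})]\label{lem:time}
The algorithm can be implemented within the time stated in \ref{A3}, in such a way that $I(Q)\le2\gamma M(Q)$ for all top cells $Q$ whenever the loop ends.
\end{lemma}
\begin{proof}
We first settle the precision. Bump values are multiples of $\Delta^{-2}$, so labels are multiples of $\eta\Delta^{-2}$ and can be stored exactly in $O(\log n)$ bits. We compute each $f_e$ by repeated squaring, up to an additive error of $\gamma/100$. This changes each $r(v)$ by at most $\gamma/20$. So the errors of the numbers $r\cdot b$, summed over the bumps of $Q$, are at most $(\gamma/20)\cdot2\Delta|Q|\le\gamma M(Q)/10$. The error in $M(Q)$ is at most $M(Q)/10$. Therefore every step taken with the computed values has a direction $\xi$ with $r\cdot\xi\ge\gamma M(Q)/2$, and the loop ends only when $I(Q)\le2\gamma M(Q)$ for all $Q$.

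By Lemmas~\ref{lem:slopes} and~\ref{lem:progress}, the sum of $|Q|$ over all steps is at most
\[
\frac{12|U|}{\eta\gamma}=O\Bigl(\frac{|U|qL^2}{\gamma^2}\Bigr)=\tO\Bigl(\frac{|U|\beta^2}{\epsilon^3}\Bigr).
\]

In search trees we store the members of each top cell, the sums $r\cdot b$, $I(Q)$, and $M(Q)$, and the top cells that call for a step. A node $v$ contributes to at most $(k+1)(4\omega)^3$ of the sums $r\cdot b$. Its contributions depend only on its values $g_C(v)$, its incident edges, and the labels of $v$ and its neighbors. When any of these changes, we replace the contributions of $v$ in time $\tO(1)$. A step changes labels only in $Q$, so it affects at most $4|Q|$ nodes and takes time $\tO(|Q|)$. An update to $G|U$, a removal from $K$, and a move each take time $\tO(1)$. By \ref{C5}, the nodes of $U$ make $\tO(|U|)$ moves in total.
\end{proof}

\subsection{Analysis of Approximation Guarantee}

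Fix a moment at which the loop has ended. For $v\in U$ define
\[
h(v)=\Delta+\min(D,\dist_G(K,v)),\qquad y(v)=(1-2\theta)h(v)-\phi(v),\qquad z(v)=\exp(\mu y(v)).
\]
By our convention $z(o)=0$. The value $y(v)$ measures how far the label of $v$ lags behind its distance. We bound $r\cdot z$ from above by expanding $z$ in bumps, and from below by going through the edges.

\begin{lemma}\label{lem:upper}
$\displaystyle r\cdot z\le\frac1{8D}\sum_{v\in U}M(v)z(v)$.
\end{lemma}
\begin{proof}
Any two nodes $u,v$ of a cell of level $j\le k$ satisfy
\begin{equation}\label{eq:oscillation}
\mu|y(u)-y(v)|\le2^{j-k}/2 .
\end{equation}
For $j=0$ this holds because $u=v$. For $j\ge1$, the values of $h$ differ by at most $\beta2^j$ by \ref{C3}, and the labels differ by at most $4\cdot2^j$ by the definition of a cell. Since $k\ge1$ in this case, we have $\mu(\beta+4)2^k\le1/2$, and \eqref{eq:oscillation} follows.

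For each cell $S$ of level at most $k$, let $z_S$ be the value of $z$ at some node of $S$. Put $z_\top=0$. Let $z^{(j)}=\sum_Sz_Sp_S$, where $S$ ranges over level $j$. Then $z^{(0)}=z$ and $z^{(k+1)}=0$. Since the functions of each level sum to $1$,
\begin{equation}\label{eq:expansion}
z=\sum_Qp_Q\sum_{j=0}^k\bigl(z^{(j)}-z^{(j+1)}\bigr)=\sum_Q\sum_{j=0}^k\sum_{S,S'}\frac{z_S-z_{S'}}{2^j}\,b_{Q,S,S'} .
\end{equation}

Let $\zeta_Q$ be the minimum of $z$ on $Q$. We claim that each nonzero bump of $Q$ has a coefficient of absolute value at most $5\zeta_Q/\Delta$ in \eqref{eq:expansion}. For such a bump the cells $Q$, $S$, and $S'$ share a node. By \eqref{eq:oscillation}, both $z_S$ and $z_{S'}$ are therefore at most $\exp(1)\zeta_Q\le3\zeta_Q$. This proves the claim for $j=k$. For $j<k$, \eqref{eq:oscillation} also gives $|\ln z_S-\ln z_{S'}|\le\frac32\,2^{j-k}$. Hence $|z_S-z_{S'}|\le\frac92\zeta_Q2^j/\Delta$, as claimed.

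Every node lies in at most $4\omega$ top cells. Using Lemma~\ref{lem:time}, we conclude that
\[
r\cdot z\le\sum_Q\frac{5\zeta_Q}{\Delta}I(Q)\le\frac{10\gamma}{\Delta}\sum_Q\zeta_QM(Q)\le\frac{40\omega\gamma}{\Delta}\sum_{v\in U}M(v)z(v).
\]
The last factor in front of the sum equals $1/(8D)$.
\end{proof}

\begin{lemma}\label{lem:lower}
$\displaystyle r\cdot z\ge\frac1{4D}\sum_{v\in U}M(v)z(v)-3nF$.
\end{lemma}
\begin{proof}
For an edge $e=(u,v)$ with $\phi(u)\le\phi(v)$, define its \emph{deficit} as
\[
\frac{\ell_ef_e}{4D}\bigl(z(u)+z(v)\bigr)-f_e\bigl(z(u)-z(v)\bigr).
\]
Since $\ell_e\le2D$, the deficit is always at most $\frac32f_e(z(u)+z(v))$. We distinguish four cases.

\emph{Case 1: $\sigma_e<1-\theta$.} Then $f_e\le1/10$. Each node of $U$ has at most $5$ edges, so the deficits of all these edges sum to at most $\frac34\sum_{v\in U}z(v)$.

\emph{Case 2: $\sigma_e\ge1-\theta$ and $e$ is an inner edge.} Since $h(v)-h(u)\le\ell_e$, we have $y(v)-y(u)\le(1-2\theta)\ell_e-(1-\theta)\ell_e=-\theta\ell_e$. From $\mu\theta\ge1/D$ and $\ell_e\le D$ we get
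\[
z(v)\le z(u)\exp(-\ell_e/D)\le z(u)\Bigl(1-\frac{\ell_e}{2D}\Bigr).
\]
Thus $z(u)-z(v)\ge\frac{\ell_e}{2D}z(u)\ge\frac{\ell_e}{4D}(z(u)+z(v))$, and the deficit is at most $0$.

\emph{Case 3: $\sigma_e\ge1-\theta$ and $v=o$.} Then $z(v)=0$, and the deficit is at most $0$.

\emph{Case 4: $\sigma_e\ge1-\theta$ and $u=o$.} Both kinds of edges at $o$ satisfy $\ell_e\ge h(v)$. So $\phi(v)\ge(1-\theta)h(v)$, which gives $y(v)\le0$ and $z(v)\le1$. The deficit is at most $\frac32F$, and there are at most $2n$ such edges.

Substituting these bounds into \eqref{eq:gradient} yields
\[
r\cdot z\ge\frac14\sum_{v\in U}z(v)+\frac1{4D}\sum_{v\in U}z(v)\sum_{e\ni v}\ell_ef_e-3nF ,
\]
which is the claim.
\end{proof}

\begin{lemma}[Approximation Guarantee]
Properties~\ref{A1} and~\ref{A2} hold.
\end{lemma}
\begin{proof}
Lemmas~\ref{lem:upper} and~\ref{lem:lower} give $\sum_vM(v)z(v)\le24nFD$. As $M(v)\ge D$, every node has $z(v)\le24nF$, that is, $y(v)\le\theta D$. Since $h(v)\le2D$, it follows that $\phi(v)\ge h(v)-5\theta D$. This is \ref{A1}.

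Let $d=\min(D,\dist_{G|U}(K,v))$. The auxiliary graph has a path of length $\Delta+d\le2D$ from $o$ to $v$. By Lemma~\ref{lem:slopes}, $\phi(v)\le\Delta+d+2\theta D$. Hence $\delta(v)\le d+7\theta D$, which is \ref{A2}.
\end{proof}

This completes the proof of Proposition~\ref{prop:sssp}.

\section{From Covers to Cores}\label{sec:cores}

To certify that a cluster has small diameter, we will run \textsc{Labels} from a set $K$ of small diameter. Each replacement of $K$ forces a restart, so replacements must be rare.

In this section and the next, all weights of $G$ are powers of two. In particular, each edge is updated $O(\log n)$ times. Fix a set $U\subseteq V$ with $|U|\ge2$ and an integer $\rho\ge1$. For $x\in U$ let
\[
\ball(x)=\{v\in U\mid\dist_{G|U}(x,v)\le\rho\},
\]
and call $x$ \emph{heavy} if $|\ball(x)|>3|U|/4$. A \emph{core structure} maintains a set $K\subseteq U$, initially empty. It offers an operation \textsc{Rebuild}$(x)$, which may be called only if $x$ is heavy and $\dist_{G|U}(K,x)>3\rho$. It has \emph{quality} $\Lambda$ if:
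\begin{enumerate}[label=\textbf{K\arabic*},itemsep=0pt]
\item\label{K1} Between calls to \textsc{Rebuild}, the set $K$ only loses nodes.
\item\label{K2} Any two nodes of $K$ are at distance at most $\Lambda\rho$ in $G$.
\end{enumerate}

\begin{proposition}\label{prop:core}\leavevmode
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item There is a core structure of quality $0$ that takes constant time per call. Against an oblivious adversary, the expected number of calls is at most $4/3$.
\item Assume we have a cut player with overhead $\Gamma$, and that a $(2^j,\beta)$-cover of $G$ is maintained for every $j\ge1$ with $2^j\le\rho/\beta$. Then there is a core structure whose quality $\Lambda=O(\Gamma^5\log^2n)$ does not depend on $\beta$. For every update sequence, the number of calls is $\tO(\beta\Gamma^3)$ and the total time is $|U|\poly(\beta,\Gamma,\log n)$. Apart from the cut player, the structure is deterministic.
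\end{enumerate}
\end{proposition}

\begin{proof}[Proof of part (a)]
Each call sets $K=\{c\}$ for a fresh uniformly random $c\in U$. Consider the last version of the graph that has a heavy node $x^*$, and let $B^*$ be the ball of $x^*$ in that version. (If there is no such version, there is no call.) We can choose $B^*$ as a function of $U$ and the update sequence alone. So each call picks $c\in B^*$ with probability more than $3/4$, whatever happened before.

Suppose this occurs, and let $x$ be heavy then or later. The ball of $x$ meets $B^*$. Distances never decrease, so all nodes of $B^*$ are within distance $\rho$ of $x^*$ in $G|U$ at that time. Hence $\dist_{G|U}(c,x)\le3\rho$, and no further call is allowed.
\end{proof}

The rest of this section proves part (b). It is not needed for the oblivious version of our results.

\subsection{Flows with Shared Capacities}

Define a multigraph $H$ on $U$ as follows. For every edge $(u,v)$ of $G|U$ and every power of two $\ell$ with $w(u,v)\le\ell\le\rho$, it contains an edge $(u,v)$ of length $\ell$. An update to $G$ only deletes edges of $H$. The graph $H$ has $\tO(|U|)$ edges, and its distances are at least those of $G$. Every path of weight at most $\rho$ in $G|U$ appears in $H$ with the same length. Set
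\[
Z=3\rho|U|,\qquad Y=20Z\ln Z .
\]
The total length of the edges of $H$ is at most $\frac32|U|\cdot2\rho=Z$.

A \emph{request} is a pair of disjoint sets $A,B$ of equal size that lie in the ball of one currently heavy node. We route many requests within common capacities, whose cost does not depend on the number of requests. The analysis uses the logarithmic potential familiar from online network design~\cite{AAABN06} and congestion balancing~\cite{BPS20}.

\begin{lemma}\label{lem:capacities}
For any given integer $T\ge1$, a deterministic algorithm serves up to $T$ requests, interleaved with updates, in time $\tO(T^3|U|)$ each. It maintains nondecreasing capacities $\kappa_e\ge1$ on all edges of $H$, including the deleted ones, with $\cost(\kappa)\le Y$. It answers a request $(A,B)$ with an integral acyclic flow $\hat f$ in the current $H$ that has demand $\mathbf 1_B-\mathbf 1_A$ and satisfies $|\hat f_e|\le2\kappa_e$ for all $e$.
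\end{lemma}
\begin{proof}
Initially all capacities are $1$. Let $\psi(t)=\exp(\sqrt{t^2+T^{-2}})$. The exponent has first derivative in $[-1,1]$ and second derivative in $[0,T]$. Hence
\begin{equation}\label{eq:psi}
\ln\psi(t)\ge|t|,\qquad|\psi'(t)|\le\psi(t),\qquad0\le\psi''(t)\le2T\psi(t).
\end{equation}

\emph{The algorithm.} Let $d=\mathbf 1_B-\mathbf 1_A$. For $\pi\colon U\to\mathbb R$ and a current edge $e$ oriented from $u$ to $v$, write $\pi_e=(\pi(v)-\pi(u))/\ell_e$. Define
\[
\Psi(\pi)=d\cdot\pi-\sum_{e\text{ current}}\ell_e\kappa_e\psi(\pi_e).
\]
Let $\kappa^\pi_e=\kappa_e\psi(\pi_e)$ for current edges and $\kappa^\pi_e=\kappa_e$ for deleted edges. The gradient $r$ of $\Psi$ is $d$ minus the demand of the flow $f_e=\kappa_e\psi'(\pi_e)$. It sums to zero on each component of $H$, because $A\cup B$ lies in one component.

Start with $\pi=0$. Apply Lemma~\ref{lem:transshipment} to $r$ to get a flow $f'$ and a vector $z$. If $\cost(f')>Z/T$, add $\eta'z$ to $\pi$, where $\eta'=Z/(8T^2Y)$, and repeat. Otherwise set $\kappa_e\gets\kappa^\pi_e+|f'_e|$ for all $e$. The flow $f+f'$ has demand $d$, and by \eqref{eq:psi} it respects the new capacities. Lemma~\ref{lem:rounding} turns it into the required $\hat f$, since $\lceil\kappa_e\rceil\le2\kappa_e$.

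\emph{The cost of the capacities.} Call $\pi$ \emph{good} if $\Psi(\pi)\ge\Psi(0)$. Consider request number $t\le T$, and assume inductively that all earlier requests ended with a good vector. Let $x_i$ be the heavy node of request $i$.

For each node $v$ that occurs in one of the first $t$ requests, let $i\le t$ be the last one in which it occurs. The ball of $x_i$ at request $i$ meets the ball of $x_t$ at request $t$, because both have more than $3|U|/4$ nodes. So at request $i$ the graph $H$ has a path $P_v$ of length at most $3\rho$ from $v$ to $x_t$. This path is also present at all earlier requests. Let $\kappa^*_e$ be the number of paths $P_v$ that use $e$. Then $\cost(\kappa^*)\le Z$.

In any of the first $t$ requests we have $d\cdot\pi=\sum_vd(v)(\pi(v)-\pi(x_t))$. Summing along the paths $P_v$ and using \eqref{eq:psi} gives
\begin{equation}\label{eq:comparison}
d\cdot\pi\le\sum_{e\text{ current}}\ell_e\kappa^*_e|\pi_e|\le\sum_e\ell_e\kappa^*_e\ln(\kappa^\pi_e/\kappa_e).
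\end{equation}
If $\pi$ is good, then $\cost(\kappa^\pi)\le\exp(1/T)\cost(\kappa)+d\cdot\pi$. Let $\kappa'$ be either $\kappa^\pi$ or, if the request ends with $\pi$, the new capacity vector. In both cases
\[
\cost(\kappa')\le\exp(1/T)\cost(\kappa)+\sum_e\ell_e\kappa^*_e\ln(\kappa'_e/\kappa_e)+Z/T .
\]
Chain these inequalities over the $t\le T$ requests. The logarithms are nonnegative and telescope, the initial cost is at most $Z$, and each capacity is at most the total cost. So the cost $c$ of the vector $\kappa'$ in request $t$ satisfies
\[
c\le\exp(1)\,(Z+Z\ln c+Z)\le3Z(2+\ln c).
\]
Since $Z\ge6$, this implies $c\le Y$. By \eqref{eq:comparison}, every good $\pi$ also has $\Psi(\pi)\le d\cdot\pi\le Z\ln Y\le Y$. Taking $\pi=0$ shows $\Psi(0)\ge-Y$.

\emph{The number of iterations.} Suppose $\pi$ is good and the algorithm continues. Then $r\cdot z>Z/(2T)$. During the step each $\pi_e$ changes by at most $\eta'\le1/2$, so $\psi(\pi_e)$ at most doubles. By \eqref{eq:psi}, the second derivative of $\Psi$ in direction $z$ has absolute value at most $4T\cost(\kappa^\pi)\le4TY$ throughout the step. The gain is therefore at least
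\[
\frac{\eta'Z}{2T}-2TY\eta'^2=\frac{Z^2}{32T^3Y}.
\]
So all iterates are good, which completes the induction, and there are $O(T^3Y^2/Z^2)=O(T^3\log^2n)$ iterations.

All numbers above are polynomially bounded, the gain per iteration is at least inverse polynomial, and the bound on $c$ has constant slack. Thus $O(\log n)$ bits of precision suffice. We round $\pi$ and the flows to a fine grid, restore the exact demand along a spanning forest, and round the capacities up.
\end{proof}

\subsection{Monitoring Flow Paths}

The paths of such a flow may have far more than $\tO(|U|)$ edges in total, so we cannot list them. The next lemma lets us monitor them implicitly. When some edges of $H$ are \emph{marked}, the \emph{marked length} of a path is the total length of its marked edges.

\begin{lemma}\label{lem:paths}
Given an integral acyclic flow in $H$ with demand $\mathbf 1_B-\mathbf 1_A$, a deterministic algorithm with total time $\tO(|U|)$ does the following. It fixes a decomposition of the flow into paths $P_a$, $a\in A$, that match $A$ to $B$, and outputs their endpoints and lengths. Then, while edges are marked online, it explicitly maintains for each path a counter that lies between one third of its marked length and its marked length.
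\end{lemma}
\begin{proof}
Visit the nodes in topological order and assign to each edge a sequence of elements of $A$. At a node $v$, concatenate the sequences of the incoming edges. If $v\in A$, append $v$. If $v\in B$, remove one element and match it to $v$. Split the rest among the outgoing edges according to their flow values. The path $P_a$ consists of the edges whose sequence contains $a$. No sequence repeats an element.

Store the sequences in the leaves of balanced binary trees, whose height is at most some $h=O(\log n)$. Perform splits and concatenations by path copying, so that no tree node is ever modified and there is one leaf for each $a$. This creates $\tO(|U|)$ tree nodes. A tree node has at most two children but may have many parents.

For a tree node $\alpha$, let $\lambda(\alpha)$ be the total length of the marked edges whose tree contains $\alpha$. Let $\lambda_0(\alpha)$ be the total length of the marked edges whose tree has root $\alpha$. A tree that contains $\alpha$ below its root contains exactly one parent of $\alpha$. Hence
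\[
\lambda(\alpha)=\lambda_0(\alpha)+\sum_{\alpha'\text{ parent of }\alpha}\lambda(\alpha').
\]
At the leaf $a$, this is the marked length of $P_a$. Evaluating the recurrence once as if all edges were marked gives the lengths of the paths.

For the online part, each tree node $\alpha$ keeps a counter equal to $\lambda_0(\alpha)$ plus the values last announced by its parents. It announces its counter to its children whenever the counter exceeds $1+1/h$ times its previous announcement, which is initially $0$. By downward induction on the height $i$ of $\alpha$, the counter lies between $(1+1/h)^{i-h}\lambda(\alpha)\ge\lambda(\alpha)/3$ and $\lambda(\alpha)$. Counters are polynomially bounded integers. So each tree node makes $O(h\log n)$ announcements, each in constant time.
\end{proof}

\subsection{Maintaining the Core}

We use one instance of Lemma~\ref{lem:capacities} for the whole lifetime of the structure; its parameter $T$ is chosen in Lemma~\ref{lem:phases}. Set
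\[
\tau=\frac{|U|}{40\Gamma^2},\qquad \ell_{\max}=\frac{4\Gamma Y}{\tau}=O(\Gamma^3\rho\log n).
\]

A call \textsc{Rebuild}$(x)$ starts a \emph{phase}. Let $X$ be $\ball(x)$, with one node removed if its size is odd. Then $|X|\ge\frac23|\ball(x)|>|U|/2$. Play the cut-matching game on $X$, answering each bisection with the matching obtained from Lemmas~\ref{lem:capacities} and~\ref{lem:paths}. The union of the matchings is the \emph{witness}. It is regular of degree at most $\Gamma$, so its conductance is at least $\Gamma^{-2}$. Each witness edge corresponds to a path in $H$, and at most $2\Gamma\kappa_e$ of these paths use an edge $e$.

At the start of a phase no edge is marked. We mark an edge of $H$ when it is deleted, or when one of its endpoints moves in one of the given covers. We \emph{discard} a witness edge as soon as one of the following holds:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
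\item its path is longer than $\ell_{\max}$;
\item one of its two endpoints has moved during the phase;
\item the counter of its path is at least $\rho/(6\beta)$.
\end{enumerate}
The discarded edges are passed as deletions to Lemma~\ref{lem:pruning} with $\alpha=\Gamma^{-2}$, and $K$ is the set of unpruned nodes of $X$. Once more than $\tau$ edges have been discarded, we instead set $K=\emptyset$ and call the phase \emph{complete}. The witness has at least $|X|/2>|U|/4$ edges, so Lemma~\ref{lem:pruning} does allow $\tau$ deletions. Property~\ref{K1} is immediate.

\begin{lemma}[Property~\ref{K2}]
The endpoints of a witness edge that has not been discarded are at distance at most $\ell_{\max}+\rho$ in the current graph $G$. Consequently, \ref{K2} holds with $\Lambda=O(\Gamma^5\log^2n)$.
\end{lemma}
\begin{proof}
The path $P$ of such an edge has length at most $\ell_{\max}$ and marked length less than $\rho/(2\beta)$. Consider a maximal subpath of marked edges, with endpoints $u,v$ and length $t\ge1$. Each of $u$ and $v$ is an endpoint of $P$ or is incident to an unmarked edge of $P$. So neither of them has moved during the phase.

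Choose $j$ with $t<2^j\le2t$. Then $j\ge1$ and $2^j\le\rho/\beta$, so level $j$ is among the given covers. At the start of the phase we had $\dist_G(u,v)\le t$. By Observation~\ref{obs:padding}, some cluster of level $j$ contained both nodes at that time. Since they have not moved, it still does. By \ref{C3}, their current distance is at most $2\beta t$.

The unmarked edges of $P$ are still in $H$. Bridging all the marked subpaths adds at most $2\beta\cdot\rho/(2\beta)=\rho$ to their length. This proves the first claim. By Lemma~\ref{lem:pruning}, any two nodes of $K$ are joined by $O(\Gamma^2\log n)$ witness edges that have not been discarded. This proves the second.
\end{proof}

\begin{lemma}[Number of Calls and Running Time]\label{lem:phases}
For a suitable $T=\tO(\beta\Gamma^4)$, there are at most $T$ requests and $\tO(\beta\Gamma^3)$ calls to \textsc{Rebuild}. The total time is $|U|\poly(\beta,\Gamma,\log n)$.
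\end{lemma}
\begin{proof}
While a phase is not complete, at most $8\tau\Gamma^2=|U|/5$ nodes are pruned. So $|K|>|U|/4$, and $K$ meets the ball of every heavy node. A new call is therefore allowed only after the current phase is complete.

Consider an initial sequence of phases that together make at most $T$ requests, and let $\kappa$ be the capacities after the last of these. The paths of one phase have total length at most $2\Gamma Y$. So rule (i) discards at most $\tau/2$ edges per phase, and a complete phase discards more than $\tau/2$ edges by rules (ii) and (iii).

By \ref{C5}, each node moves at most $\chi=O(\log^3n)$ times in all the given covers together. Rule (ii) thus discards at most $\chi\Gamma|U|$ edges over all phases. An edge $e$ of $H$ is marked in at most $2\chi+1$ phases. Each time, it adds at most $2\Gamma\kappa_e\ell_e$ to the total marked length of the paths. So the number of edges discarded by rule (iii) over all phases is at most
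\[
\frac{(2\chi+1)\cdot2\Gamma Y}{\rho/(6\beta)}=\tO(\beta\Gamma|U|).
\]
Dividing by $\tau/2$, we see that at most $\nu=\tO(\beta\Gamma^3)$ of these phases are complete. The bound $\nu$ does not depend on $T$.

Choose $T=\lceil\Gamma(\nu+1)\rceil$. The first $\nu+1$ phases make at most $T$ requests, so they cannot all be complete. Hence there is no further call. The time bound follows from Lemmas~\ref{lem:pruning}, \ref{lem:capacities}, and~\ref{lem:paths} and the running time of the cut player.
\end{proof}

This completes the proof of Proposition~\ref{prop:core}.

\section{From Approximate SSSP to Covers}\label{sec:covers}

We now close the cycle: covers of the lower levels give a cover of the next level with the same $\beta$. Recall that the weights of $G$ are powers of two. Fix one of the two core structures of Proposition~\ref{prop:core}, and let $\Lambda$ be its quality. Set
\[
J=\lceil\log_{4/3}n\rceil,\qquad\beta=12J\omega(\Lambda+8).
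\]
This definition is not circular, because $\Lambda$ does not depend on $\beta$.

\begin{proposition}\label{prop:covers}
Let $\Delta=2^i$ with $i\ge1$. Assume that a $(2^j,\beta)$-cover of $G$ is maintained for every $j<i$. Then a $(\Delta,\beta)$-cover of $G$ can be maintained. With core structure (a), the additional time is $\tO(n)$ in expectation against an oblivious adversary. With core structure (b), it is $n\poly(\Gamma,\log n)$ for every update sequence.
\end{proposition}

\subsection{Algorithm Description}

Set $\rho=12J\omega\Delta$. Then $\beta\Delta=(\Lambda+8)\rho$ and $\rho/\beta<\Delta$.

A cluster $C$ only loses nodes after its creation. Let $U_C$ be its initial node set. Each cluster has a \emph{generation} $\gen(C)$. We start with the single cluster $V$, of generation $0$, with $g_V=\Delta$ everywhere. The \emph{mass} of a node is
\[
\mass(v)=\prod_{C\ni v}\Bigl(3-\frac{\gen(C)}{J}\Bigr),
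\]
and the mass of a set is the sum over its nodes.

Every cluster with $|U_C|\ge2$ runs a core structure on $U_C$ with radius $\rho$. Let $K_C$ be its core. The cluster also runs \textsc{Labels} on $U_C$ with source set $K_C$, depth $D=5\rho$, and $\epsilon=1/5$. Let $\delta_C$ denote the estimates. Both structures use only levels $j$ with $2^j\le\rho/\beta<\Delta$ and level $0$, which are available.

At the start and after each update, we first let these structures catch up. Then, while some such cluster $C$ contains a node $x$ with $\delta_C(x)>4\rho$, we do the following.
\begin{enumerate}
\item Let $d(v)=\dist_{G|C}(x,v)$, with $d(v)=\infty$ outside $C$. Run Dijkstra's algorithm just far enough to find the smallest $R\in\{0,2\Delta,4\Delta,\dots\}$ with
\begin{equation}\label{eq:growing}
\mass(\{v\mid R<d(v)<R+2\Delta\})\le\frac{1}{6J}\mass(\{v\mid d(v)\le R\}).
\end{equation}
Let $C'=\{v\mid d(v)<R+2\Delta\}$.
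\item If $|C'|>3|U_C|/4$, call \textsc{Rebuild}$(x)$ and restart \textsc{Labels} from the new core.
\item Otherwise \emph{split} $C$. Create the cluster $C'$ with generation $\gen(C)+1$, and set
\begin{align*}
g_{C'}(v)&\gets\min\bigl(g_C(v),\max(0,R+2\Delta-d(v))\bigr),\\
g_C(v)&\gets\min\bigl(g_C(v),\max(0,d(v)-R)\bigr).
\end{align*}
Start the structures of $C'$.
\end{enumerate}
In a split, exactly the nodes with $d(v)\le R$ leave $C$, and exactly the nodes of $C'$ move.

\subsection{Properties of the Cover}

\begin{lemma}[Properties~\ref{C1} and~\ref{C2}]
Properties~\ref{C1} and~\ref{C2} hold at all times.
\end{lemma}
\begin{proof}
They hold initially, and updates to $G$ preserve them. Consider a split. On an edge with both ends in $C$, each new function is a minimum of two functions that satisfy \ref{C1}. On an edge with one end outside $C$, each new function is $0$ at that end and at most the old $g_C$ at the other. This proves \ref{C1}. If $d(v)\le R+\Delta$, then $g_{C'}(v)$ equals the old $g_C(v)$. Otherwise $g_C(v)$ is unchanged. This proves \ref{C2}.
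\end{proof}

\begin{lemma}[Properties~\ref{C4} and~\ref{C5}]\label{lem:overlap}
We always have $\mass(V)\le3n$, and \ref{C4} and~\ref{C5} hold. The sum of $|U_C|$ over all clusters ever created is $O(n\log^2n)$.
\end{lemma}
\begin{proof}
A cluster is nonempty when created, and $|U_C|\le(3/4)^{\gen(C)}n$. So generations are at most $J$, and every factor in the definition of mass lies in $[2,3]$.

Initially $\mass(V)=3n$. In a split, a node with $d(v)\le R$ exchanges $C$ for $C'$ and loses at least a $1/(3J)$ fraction of its mass. Any other node of $C'$ gains at most twice its mass. By \eqref{eq:growing}, the total mass does not increase. A node in $t$ clusters has mass at least $2^t$, so $t\le\omega$.

For a node $v$, consider $\sum_{C\ni v}(\gen(C)+1)$. This sum increases by at least $1$ whenever $v$ moves, is otherwise unchanged, and never exceeds $\omega(J+1)$. This proves \ref{C5}. The last claim follows because a split that creates $C'$ moves all nodes of $U_{C'}$.
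\end{proof}

\begin{lemma}[Property~\ref{C3}]
Every call to \textsc{Rebuild} is allowed, and \ref{C3} holds whenever the loop ends.
\end{lemma}
\begin{proof}
Each value of $R$ that violates \eqref{eq:growing} increases the mass of $\{v\mid d(v)\le R\}$ by a factor of more than $1+1/(6J)$ when $R$ advances by $2\Delta$. This mass starts at $2$ or more and never exceeds $3n$. Since $(1+1/(6J))^{6J\omega}\ge3n$, fewer than $6J\omega$ values are rejected. Thus $R+2\Delta\le\rho$.

So $C'$ lies in the ball of radius $\rho$ around $x$ in $G|U_C$, and in Step~2 the node $x$ is heavy. By \ref{A2}, we also have $\dist_{G|U_C}(K_C,x)\ge\delta_C(x)-\rho>3\rho$. The call is therefore allowed.

Property~\ref{C3} is trivial if $|U_C|=1$. Otherwise, when the loop ends, every $v\in C$ has $\delta_C(v)\le4\rho<D$. By \ref{A1}, it follows that $\dist_G(K_C,v)\le4\rho$. By \ref{K2}, any two nodes of $C$ are at distance at most $(\Lambda+8)\rho=\beta\Delta$.
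\end{proof}

\begin{lemma}[Running Time]
The algorithm runs within the time stated in Proposition~\ref{prop:covers}.
\end{lemma}
\begin{proof}
Degrees are bounded, so Step~1 and the changes to the functions in a split take time $\tO(|C'|)$. We charge this to the new cluster in case of a split, and to the call to \textsc{Rebuild} otherwise.

The graph $G|U_C$ receives $O(|U_C|\log n)$ updates. By \ref{A3}, each run of \textsc{Labels} for $C$ therefore takes time $\tO(|U_C|\beta^2)$. The number of runs is one more than the number of calls. Each node keeps a list of the clusters $C$ for which it lies in $U_C$, so updates and moves reach only the structures they concern.

By Proposition~\ref{prop:core}, the time spent on $C$ is $|U_C|\poly(\Gamma,\log n)$ with core structure (b). With core structure (a) it is $\tO(|U_C|)$ in expectation, conditioned on everything up to the creation of $C$. Summing over the clusters with Lemma~\ref{lem:overlap} gives the claim.
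\end{proof}

\section{Putting Everything Together}\label{sec:together}

We first stack the levels. We then reduce general graphs to standard graphs by the usual scaling technique, which is also used in~\cite{HKN18}.

\begin{lemma}\label{lem:hierarchy}
In a standard graph, $(2^j,\beta)$-covers for all $2^j$ up to any fixed polynomial in $n$ can be maintained with each of the following guarantees.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $\beta=O(\log^2n)$. The covers are always correct, and the expected total time against an oblivious adversary is $\tO(n)$.
\item $\beta=\polylog n$. With high probability against an adaptive adversary, the covers are correct at all times and the total time is $\tO(n)$.
\item Given a deterministic cut player with overhead $\Gamma$, the algorithm is deterministic, $\beta=\poly(\Gamma,\log n)$, and the total time is $n\poly(\Gamma,\log n)$.
\end{enumerate}
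\end{lemma}
\begin{proof}
Round all weights down to powers of two. A $(\Delta,\beta)$-cover of the rounded graph is a $(\Delta,2\beta)$-cover of the given graph. Apply Proposition~\ref{prop:covers} to the rounded graph for each of the $O(\log n)$ levels. Process every update in increasing order of level. Each level is maintained once and is shared by all structures above it, so the running times add.

In (b), the only random choices are those of the cut player. Each game uses fresh random bits, and no update occurs during a game. By Lemma~\ref{lem:game}, it succeeds with high probability conditioned on the entire past. Only polynomially many games are played up to and including the first failure, so a union bound applies.
\end{proof}

\subsection{Approximate SSSP}

\begin{theorem}\label{thm:main}
Let $G$ be an undirected graph with integer weights between $1$ and $W$ that undergoes edge deletions and weight increases. Let $s$ be a node and let $0<\epsilon\le1$. Estimates with
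\[
\dist_G(s,v)\le\delta(s,v)\le(1+\epsilon)\dist_G(s,v)\qquad\text{for all nodes }v
\]
can be maintained, with constant query time, by each of the following algorithms.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item An algorithm that is always correct and has expected total update time $\tO(m\epsilon^{-3}\log W)$ against an oblivious adversary.
\item An algorithm that, with high probability against an adaptive adversary, is correct at all times and has total update time $\tO(m\epsilon^{-3}\log W)$.
\item A deterministic algorithm with total update time $m\epsilon^{-3}\log W\cdot\poly(\Gamma,\log n)$, given any deterministic cut player with overhead $\Gamma$. In particular, the last factor can be taken to be $2^{O(\log^{2/3}n(\log\log n)^{1/3})}$.
\end{enumerate}
\end{theorem}
\begin{proof}
We pass on a weight increase only when the weight exceeds $1+\epsilon$ times the value last passed on, and we multiply all answers by $1+\epsilon$. This loses a factor $1+\epsilon$ and leaves $O(\epsilon^{-1}\log W)$ updates per edge. If $\epsilon<1/n$, we run Dijkstra's algorithm after each of them, in time $\tO(m)=\tO(\epsilon^{-2})$, and we are done. So assume $\epsilon\ge1/n$. It suffices to achieve ratio $1+O(\epsilon)$, so we may also assume that $1/\epsilon$ is an integer and at least $2$. From now on $G$ denotes the graph with the weights that were passed on.

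Let $N=2m$ and $D=8N/\epsilon$. For $0\le i\le\lfloor\log_2(nW)\rfloor$, put $u_i=\epsilon2^i/N$, so that $u_iD=2^{i+3}$. Define a graph $G_i$ as follows. Replace each node $v$ by a path of unit-weight edges that has one node for each initial edge at $v$, and identify $v$ with one node of this path. Attach each edge $e$ of $G$ to its two designated nodes and give it weight $\lceil w(e)/u_i\rceil$. Remove it once $w(e)>2^{i+3}$. Then $G_i$ is a standard graph with $N$ nodes. We always have $\dist_G(s,v)\le u_i\dist_{G_i}(s,v)$. A simple path in $G_i$ has fewer than $N$ edges, so
\begin{equation}\label{eq:scaling}
u_i\dist_{G_i}(s,v)\le\dist_G(s,v)+\epsilon2^i\qquad\text{if }\dist_G(s,v)\le2^{i+3}.
\end{equation}

In each $G_i$, maintain the covers of Lemma~\ref{lem:hierarchy} and run \textsc{Labels} on all nodes with $K=\{s\}$, depth $D$, and accuracy $\epsilon$. Let $\delta_i$ be its estimates. Every node $v\ne s$ keeps an index $i(v)$, initially $0$, which it increases as long as $\delta_{i(v)}(v)\ge D$. Its answer is $u_{i(v)}\delta_{i(v)}(v)$, or $\infty$ if the index has left the range. The answer for $s$ is $0$.

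If $v$ is disconnected from $s$, then \ref{A1} gives $\delta_i(v)\ge D$ for all $i$, and the answer is $\infty$. Otherwise let $i^*=\lfloor\log_2\dist_G(s,v)\rfloor$. By \eqref{eq:scaling} and \ref{A2},
\[
\delta_{i^*}(v)\le3N/\epsilon+8N<D .
\]
Since $i^*$ never decreases, the index $i=i(v)$ is always at most $i^*$. From $\delta_i(v)<D$ and \ref{A1} we get $\dist_G(s,v)\le u_i\delta_i(v)<2^{i+3}$. So \eqref{eq:scaling} applies, and \ref{A2} gives
\[
u_i\delta_i(v)\le\dist_G(s,v)+\epsilon2^i+8\epsilon2^i\le(1+9\epsilon)\dist_G(s,v).
\]

An update of $e$ is forwarded to $G_i$ only if the new weight exceeds $u_i$ and the old weight is at most $2^{i+3}$; a deletion counts as new weight $\infty$. These indices $i$ form an interval, and each $G_i$ receives $\tO(1/\epsilon)$ updates per edge. By \ref{A3}, \textsc{Labels} takes time $\tO(m\beta^2/\epsilon^3)$ in each of the $O(\log(nW))$ graphs. The three statements now follow from Lemma~\ref{lem:hierarchy}, with a union bound over $i$ in (b) and with Lemma~\ref{lem:game} in (c).
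\end{proof}

\subsection{Approximate APSP}

The covers themselves form a distance oracle.

\begin{theorem}\label{thm:apsp}
For $W\le n^{O(1)}$, there is a decremental algorithm with total update time $\tO(m)$ that answers a query $(u,v)$ in time $O(\log^2n)$ with a value between $\dist_G(u,v)$ and $\alpha\dist_G(u,v)$. Here $\alpha=O(\log^2n)$ in the sense of Theorem~\ref{thm:main}(a), and $\alpha=\polylog n$ in the sense of Theorem~\ref{thm:main}(b).
\end{theorem}
\begin{proof}
Multiply all weights by $N=2m$, and replace the nodes by paths of unit-weight edges as above. The result is a standard graph $G'$ with $N\dist_G\le\dist_{G'}\le2N\dist_G$ on the original nodes. Maintain the covers of Lemma~\ref{lem:hierarchy} for $G'$, up to a level with $2^j>2NnW$.

For $u\ne v$, find the smallest level $j$ at which $u$ and $v$ share a cluster, and return $\beta2^j/N$. Return $\infty$ if there is no such level. Comparing the sorted lists of clusters takes time $O(\omega)$ per level. By \ref{C3}, $\dist_{G'}(u,v)\le\beta2^j$. By Observation~\ref{obs:padding}, $\dist_{G'}(u,v)\ge2^{j-1}$, and a level $j$ exists whenever $u$ and $v$ are connected. So the stretch is at most $4\beta$.
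\end{proof}

\section{Conclusion}\label{sec:conclusion}

For constant $\epsilon$ and polynomial weights, maintaining approximate distances from a source through all deletions in an undirected graph costs only a polylogarithmic factor more than computing them once. This holds even against an adaptive adversary.

We do not know how to achieve this bound deterministically. By Theorem~\ref{thm:main}(c), it would suffice to solve a static problem, namely to find a deterministic cut player with polylogarithmic overhead. A second question is whether approximate shortest \emph{paths} can be reported against an adaptive adversary within the same update time. A third is whether the factor $\epsilon^{-3}$ can be lowered to $\epsilon^{-1}$, as in~\cite{CLMW26}, without bringing back a subpolynomial overhead. Finally, our covers rely on the symmetry of distances, and we leave open whether polylogarithmic overhead is possible in directed graphs.

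\end{document}
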